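# Hajir's conjecture on Laguerre polynomials has at most finitely many exceptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hajir conjectured that for all $n\ge1$ and $r\ge0$ the Laguerre polynomial $L_n^{(-1-n-r)}$ is irreducible over $\mathbb Q$, with Galois group containing $A_n$. We prove both assertions for all pairs $(n,r)$ outside an effectively bounded finite set.

## 1. Introduction

For integers $n\ge1$ and $r\ge0$ put
$$L_n^{\langle r\rangle}(X)=\sum_{j=0}^n\binom{n-j+r}{n-j}\frac{X^j}{j!}.$$
Up to a constant factor, this is the Laguerre polynomial $L_n^{(-1-n-r)}$, and also the numerator of the $[n/r]$ Padé approximant to $e^X$. The case $r=0$ gives Schur's truncated exponentials, and $r=n$ gives the Bessel polynomials. Hajir [H, Conjectures 1.1 and 1.2] conjectured that $L_n^{\langle r\rangle}$ is always irreducible over $\mathbb Q$ and that its Galois group contains $A_n$.

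**Previous results.** The conjecture is known in the following cases.

- For $r\le60$, by Jindal, Laishram and Sarma [JLS], after work of Schur, Hajir, Sell, and Nair and Shorey. Irreducibility is known for $r\le88$ [NS].
- For $r=n$. Filaseta [F] proved irreducibility for all but finitely many $n$, and Filaseta and Trifonov [FT] for all $n$. The Galois group is due to Grosswald [Gr].
- For $n>\exp\big(r(1+1.2762/\log r)\big)$ [JLS], improving the main theorem of [H].
- For $n\le4$ [H, Theorem 6.3].
- For each fixed $n\ge5$ and all but finitely many $r$, by Hajir and Wong [HW]. This result is ineffective and not uniform in $n$.

Irreducibility is also known under arithmetic conditions such as $\gcd\big(n,\binom{n+r}r\big)=1$ [H]. For a general large $n$, these results leave open the values $r\neq n$ between about $\log n$ and an ineffective bound. We close this gap.

**Theorem.** *There is an effectively computable absolute constant $C$ such that, for all $n\ge1$ and $r\ge0$ with $n+r\ge C$, the polynomial $L_n^{\langle r\rangle}$ is irreducible over $\mathbb Q$ and its Galois group is $A_n$ or $S_n$.*

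In particular, in every sufficiently large degree the conjecture holds for all $r$. The denominator of the $[n/r]$ approximant is proportional to $L_r^{\langle n\rangle}(-X)$. So all but finitely many of the nonconstant numerators and denominators in the whole Padé table of $e^X$ are irreducible, with alternating or symmetric group. Schur's discriminant formula (see [H]) decides which group occurs.

The theorem reduces the conjecture to a finite computation but does not finish it. We have not computed $C$, and the value given by the proof would be far too large for a search. The Galois assertion uses the classification of finite simple groups; the irreducibility assertion does not.

**Notation.** Put
$$s=r+1,\qquad N=n+r,\qquad N_m=N+1-m\quad(1\le m\le n),$$
$$f=f_{n,s}=n!\,L_n^{\langle r\rangle}=\sum_{j=0}^n\binom nj(s)_jX^{n-j},$$
where $(s)_j=s(s+1)\cdots(s+j-1)$. Let $G\le S_n$ be the Galois group of $f$. We assume $n\ge3$, and "factor" means monic factor in $\mathbb Z[X]$. For each prime $p$, fix an extension of $v_p$ to $\overline{\mathbb Q}$. All constants are effective.

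**Method.** The argument depends on the size of $N$.

- In §3 we show that $f$ has no factor of small degree, by comparing the complex and $p$-adic sizes of $f'$ at the roots. Comparisons of this kind were used by Deng [D] for Legendre polynomials and by Nguyen-Dang [ND] for Jacobi polynomials. Newton polygons, used as in Coleman [C] and [H], then settle $N\le n^A$.
- In §4 an energy inequality extends the range to $N\le\exp(n^\delta)$.
- In §5 we use the fact that the roots lie in a vertical strip whose width is independent of $r$. A factorization then forces two of $s,s+1,s+3$ to have small radical, and Baker's theory gives irreducibility for all larger $N$. Simultaneous linear forms in logarithms give the Galois group up to $N=\exp(n^{O(1)})$.
- In §6 a form of Runge's method treats all remaining $N$. It applies because complex conjugation acts on the roots as the monodromy at $s=\infty$.

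We use three facts about a group $G\le S_n$.

- **(G1)** If $G$ is transitive and its order is divisible by a prime $p$ with $n/2<p\le n-3$, then $G\supseteq A_n$ (Jordan; see [DM, §3.3]).
- **(G2)** If $G$ is primitive and contains an $m$-cycle with $2\le m\le n-3$, then $G\supseteq A_n$ [J, Corollary 1.3].
- **(G3)** If $G$ is 6-transitive, then $G\supseteq A_n$ (see [DM, §7.3]).

We also use an observation of Erdős.

- **(E)** From $w$ consecutive positive integers, delete one at which $v_p$ is largest. The product of the others has valuation at most $v_p((w-1)!)$.

Indeed, each remaining integer has valuation at most that of its distance from the deleted one.

## 2. The roots

The coefficient of $X^l$ in $f$ is $\binom nlN_{l+1}\cdots N_n$. The ratio of the coefficient of $X^{l+1}$ to that of $X^l$ is $(n-l)/((l+1)(N-l))$. Hence
$$Xf''=(X+N)f'-nf.\tag{1}$$
Since $f(0)\ne0$, the roots are simple. For a root $x$ put $u_j=f^{(j)}(x)/f'(x)$. Differentiating (1) gives
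$$u_0=0,\qquad u_1=1,\qquad xu_{j+2}=(x+N-j)u_{j+1}-(n-j)u_j.\tag{2}$$
If $x'\neq x$ is another root, Taylor's formula gives
$$1+\sum_{j=2}^n\frac{u_j}{j!}(x'-x)^{j-1}=0.\tag{3}$$

**Lemma 2.1.** *Let $x\ne x'$ be complex roots of $f$. Then*

*(a) $|\operatorname{Re}x+s|\le n-1$ and $1\le|x|\le3N$;*

*(b) $|xf'(x)|\ge(n/40)^n$;*

*(c) $|x-x'|>1/(3N)$.*

*Proof.* Put $M=\sqrt{nN}$ and $\beta_j=jN_j\le M^2$. The polynomials $F_0=1$ and $F_j=f_{j,N_j}$ are the monic Laguerre polynomials with parameter $-N-1$, and $F_n=f$. The standard identities [Sz, §5.1] read
$$F_{j+1}=(X+N-2j)F_j+\beta_jF_{j-1},\qquad Xf'=nf-\beta_nF_{n-1}.$$

(a) By the recurrence, $f$ is the characteristic polynomial of $D+iB$. Here $D=\operatorname{diag}(2j-N)_{0\le j<n}$, and $B$ is real, symmetric and tridiagonal, with zero diagonal and off-diagonal entries $\sqrt{\beta_j}$. For a unit eigenvector $w$ we have $x=w^*Dw+i\,w^*Bw$. Therefore
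$$0\le\operatorname{Re}x+N\le2n-2,\qquad|\operatorname{Im}x|\le2M.$$
This gives both upper bounds. The coefficients of $f$ are positive and nonincreasing in $l$, so $|x|\ge1$ by the Eneström–Kakeya theorem.

(b) Put $\mu_j=\max(|F_j(x)|,M|F_{j-1}(x)|)$. For $1\le j<n$ we have $|x+N-2j|\le4M$, so the recurrence gives $\mu_j\le5M\mu_{j+1}/\beta_j$. Since $\mu_1\ge M$ and $\mu_n=M|F_{n-1}(x)|$,
$$|xf'(x)|=\beta_n|F_{n-1}(x)|\ge\frac{\beta_1\cdots\beta_n}{(5M)^{n-1}}.$$
Finally $N_j\ge N(n+1-j)/n$, so $\beta_1\cdots\beta_n\ge n!^2(N/n)^n\ge(M/e)^{2n}$. Now use $M\ge n$ and $5e^2<40$.

(c) By (2) and $|x|\ge1$, we have $|u_j|\le(3N)^{j-1}$. If $|x-x'|\le1/(3N)$, the sum in (3) has modulus at most $e-2<1$, which is impossible. ∎

Put $\epsilon_p=1/(p-1)$ for $p\le n$, and $\epsilon_p=0$ for $p>n$.

**Lemma 2.2.** *Let $x\ne x'$ be roots of $f$, and let $v=v_p$.*

*(a) We have $v(x-x')\le v(x)+\epsilon_p$.*

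*(b) If $v(x)=0$, then $v(f'(x))=0$. If $v(x)>0$, then*
$$v(xf'(x))\le\frac n{p-1}+5\log_pN.$$

*Proof.* (a) By (2), each $x^{j-1}u_j$ is an algebraic integer. Also $v(j!)\le(j-1)\epsilon_p$ for $1\le j\le n$. If (a) failed, every term of the sum in (3) would have positive valuation.

(b) Define
$$Q=\sum_{j=0}^r(-1)^j\binom rj(n+1)_jX^{r-j},\qquad R=\sum_{l\ge0}\frac{X^{N+1+l}}{l!\,(s+l)_{n+1}}.$$
Since $Q=(-1)^rf_{r,n+1}(-X)$, it satisfies $XQ''=(N-X)Q'+rQ$. Hence $e^XQ$ solves (1). Comparing coefficients shows that $R$ also solves (1).

The Wronskian of two solutions of (1) is a constant multiple of $X^Ne^X$. Comparing highest and lowest coefficients respectively, we obtain
$$f\cdot(Q+Q')-f'Q=X^N,\qquad fR'-f'R=X^Ne^X.\tag{4}$$
Thus $f'(x)Q(x)=-x^N$, which settles the case $v(x)=0$. Otherwise $p\mid f(0)$, so $p\le N$.

Suppose $0<v(x)\le1/(p-1)$. We have
$$-\frac{n!}{xf'(x)}=\sum_{j=0}^r(-1)^j\binom rj\frac{(n+j)!}{x^{n+j+1}}.$$
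For $l\le N$, Legendre's formula gives $v(l!)\ge l/(p-1)-1-\log_pN$. So each term has valuation at least $-3\log_pN$. The claim follows because $v(n!)\le n/(p-1)$.

Suppose $v(x)>1/(p-1)$. The denominator of $v(x)$ is at most $n$, so $v(x)-1/(p-1)\ge N^{-2}$. By (E),
$$v\Big(\frac{x^l}{l!\,(s+l)_{n+1}}\Big)\ge\frac l{N^2}-v(n!)-\log_p(N+1+l)\ge-v(n!)-5\log_pN.$$
The last step uses $N+1+l\le N^5\big(1+l/(2N^2)\big)$. The series in (4) converge $p$-adically at $x$, and $e^x$ is a unit. The claim now follows from
$$-\frac{e^x}{xf'(x)}=\sum_{l\ge0}\frac{x^l}{l!\,(s+l)_{n+1}}.\qquad∎$$

**Lemma 2.3.**

*(a) Let $p>n$ and $v_p(N_m)=e\ge1$. Then $m$ roots of $f$ have valuation $e/m$ and the others are units. If $\gcd(e,m)=1$, then $G$ contains an $m$-cycle.*

*(b) Let $n/2<p\le n$, and suppose that $p^2$ divides no $N_m$. Then $f$ has a root of valuation $1/p$.*

*Proof.* (a) The coefficient of $X^l$ has valuation $e$ for $l<m$ and $0$ for $l\ge m$. The Newton polygon gives the first assertion. Since $p\nmid n!$, inertia at $p$ is tame, hence cyclic. It fixes the unit roots, which are simple modulo $p$ by Lemma 2.2(b). If $\gcd(e,m)=1$, it is transitive on the other $m$ roots.

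(b) Put $a=n-p$, and choose $0\le b<p$ with $p\mid s+b$. The coefficient of $X^{n-j}$ has valuation
$$w_j=\mathbf 1_{a<j<p}+\mathbf 1_{j>b}+\mathbf 1_{j>b+p}.$$
Put $u=\min(a,b)$. Then $w_j=0$ for $j\le u$, $w_j\ge1$ for $j>u$, and $w_{u+p}=1$. If $u+p<j\le n$, then $u=b$, and so $w_j\ge2>(j-u)/p$. Hence the segment from $(u,0)$ to $(u+p,1)$ is an edge of the Newton polygon. ∎

## 3. Small factors, and the range $N\le n^A$

**Proposition 3.1.** *If $n$ exceeds an absolute constant, every nonconstant factor of $f$ has degree at least $n/(\log N)^3$.*

*Proof.* Suppose that $g$ is a factor of degree $k$ with $1\le k<n/(\log N)^3$. Let $\mathcal P$ be the set of primes dividing $g(0)$, and put $Y=2n/(\log N)^2\ge2$. By Lemma 2.1(a),
$$\sum_{p\in\mathcal P}\log p\le k\log(3N)\le Y.$$
Hence $|\mathcal P|\le2Y$. Splitting at $p=Y$ and using Mertens' estimate, we also get
$$\sum_{p\in\mathcal P}\frac{\log p}{p-1}\le\log Y+O(1).$$

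Consider the nonzero integer $Z=\prod_{g(x)=0}xf'(x)$. By Lemma 2.2(b), only primes in $\mathcal P$ divide $Z$, and
$$\log|Z|\le k\sum_{p\in\mathcal P}\Big(\frac{n\log p}{p-1}+5\log N\Big)\le kn\big(\log Y+O(1)\big).$$
But $\log|Z|\ge kn\log(n/40)$ by Lemma 2.1(b). So $n/Y=(\log N)^2/2$ is bounded, and hence so is $n$. ∎

**Proposition 3.2.** *Fix $A\ge1$. If $n$ is large in terms of $A$ and $N\le n^A$, then $G\supseteq A_n$.*

*Proof.* Call an integer $u\in(n/2,n]$ *bad* if $u^2$ divides some $N_m$. We claim that there are $O_A(n^{1-\eta})$ bad integers, for some $\eta=\eta(A)>0$.

We may assume $N\ge n^2/4$, since otherwise there are none. If $u$ is bad, then $N/u^2$ is within $4/n$ of an integer. The Fejér kernel of order $H=\lfloor\sqrt n\rfloor$ therefore bounds the number of bad integers by
$$O\Big(\frac1H\sum_{0\le h<H}|S_h|\Big),\qquad S_h=\sum_{n/2<u\le n}\exp(2\pi ihN/u^2).$$

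The terms with $h\le n^{1/4}$ contribute $O(n^{3/4})$. For each other $h$, choose an integer $q$ with $2\le q\le A+1$ such that
$$\tfrac14n^{-7/4}\le\lambda:=hN/n^{q+2}<\tfrac14n^{-3/4}.$$
The $q$th derivative of $hN/u^2$ has size $\asymp_A\lambda$ on $[n/2,n]$. With $K=2^{q-1}$, van der Corput's estimate [T, Theorems 5.9, 5.11, 5.13] gives
$$S_h\ll_A n\lambda^{1/(2K-2)}+n^{1-2/K}\lambda^{-1/(2K-2)}\ll n^{1-1/(4K)}.$$
This proves the claim.

By the prime number theorem with its classical error term, the interval $(n-n/(\log n)^4,\,n-3]$ contains $\gg n/(\log n)^5$ primes. So it contains a prime $p$ that is not bad. By Lemma 2.3(b), $p$ divides $|G|$, and $f$ has an irreducible factor of degree at least $p$. The cofactor has degree less than $n/(\log n)^4<n/(\log N)^3$, so it is constant by Proposition 3.1. Now apply (G1). ∎

## 4. The range $n^A\le N\le\exp(n^\delta)$

The next lemma says that a factor must contain nearly its proportional share of the roots near $0$ at the primes $p>n$. It rests on the positivity of energy at every place, an idea familiar from adelic equidistribution [FR].

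**Lemma 4.1.** *Let $g$ be a factor of $f$ of degree $k$, and put $\theta=k/n$. Let $t_p$ be the number of roots of $g$ with $v_p>0$. Then*
$$\sum_{m=1}^n\ \sum_{p>n}\frac{v_p(N_m)}m\,(t_p-\theta m)^2\log p\ll k\log N.$$

*Proof.* Let $x_1,\dots,x_n$ be the roots of $f$. Put $\nu_i=1-\theta$ if $g(x_i)=0$, and $\nu_i=-\theta$ otherwise. Then $\sum\nu_i=0$ and $\sum\nu_i^2\le k$.

Put $d_{ij}=x_i-x_j$ for $i\ne j$, and $d_{ii}=x_i$. If each of $x_i,x_j$ runs over the roots of one of $g$ and $f/g$, the product of the $d_{ij}$ is a nonzero integer. Hence
$$\sum_{i,j}\nu_i\nu_j\log|d_{ij}|=\sum_pI_p\log p,\qquad I_p=\sum_{i,j}\nu_i\nu_jv_p(d_{ij}).\tag{5}$$

Spread the mass $\nu_i$ uniformly on the circle of radius $1/(6N)$ about $x_i$. The corresponding discs are disjoint by Lemma 2.1(c). The resulting measure $\mu$ has total mass zero, so
$$0\ge\iint\log|z-w|\,d\mu(z)\,d\mu(w)=\sum_{i\ne j}\nu_i\nu_j\log|d_{ij}|-\log(6N)\sum_i\nu_i^2.$$
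By Lemma 2.1(a), the left side of (5) is therefore at most $k\log(18N^2)$.

For $p\le n$ put $K_{ij}=v_p(d_{ij})+\epsilon_p\mathbf 1_{i=j}$. Lemma 2.2(a) gives $0\le K_{ij}\le K_{ii}$. For each $u\ge0$, the condition $K_{ij}>u$ defines an equivalence relation on $\{i:K_{ii}>u\}$. So the matrix $(\mathbf 1_{K_{ij}>u})$ is positive semidefinite. Integrating over $u$ shows that $(K_{ij})$ is too. Thus $I_p\ge-k/(p-1)$, and these primes contribute at least $-O(k\log n)$ to (5).

For $p>n$, Lemma 2.2(a) gives $v_p(d_{ij})=\min(v_p(x_i),v_p(x_j))$. If $p\mid N_m$, Lemma 2.3(a) then gives $I_p=v_p(N_m)(t_p-\theta m)^2/m$. If $p$ divides no $N_m$, then $I_p=0$. ∎

For each prime $p\le n$, choose an index $m(p)$ at which $v_p(N_m)$ is largest. Write
$$N_m=a_mb_mc_m.$$
Here $c_m$ is the part of $N_m$ composed of primes $p>n$, and $b_m$ is the part composed of primes $p\le n$ with $m(p)=m$. Let $\omega$ count distinct prime factors. By (E), for large $n$,
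$$\sum_m\log a_m\le n\log n,\qquad\sum_m\omega(b_m)\le\pi(n)\le\frac{2n}{\log n}.\tag{6}$$

**Proposition 4.2.** *There are absolute constants $A$ and $\delta>0$ such that $G\supseteq A_n$ whenever $n$ is large and $n^A\le N\le\exp(n^\delta)$.*

*Proof.* Put $E=\log N/\log n$, so that $A\le E\le n^\delta$. By the fundamental lemma of the sieve [HR, Theorem 2.5], there is an absolute $\kappa>0$ with the following property. If $\delta$ is small enough and $n$ is large, at least $2\kappa n/\log E$ integers in $(n/2,n-3]$ have no prime factor $\le E$.

Let $\mathcal M$ consist of those integers $m$ among them with $b_m=1$. Take $\delta\le\min(\kappa/2,1/4)$. Then (6) gives $|\mathcal M|\ge\kappa n/\log E$.

Choose $A\ge3$ so that $\kappa/(4\log E)>1/E$ for all $E\ge A$. Since $N_m\ge\sqrt N$, (6) gives
$$\sum_{m\in\mathcal M}\log c_m\ge\tfrac12|\mathcal M|\log N-n\log n\ge\frac{\kappa n\log N}{4\log E}.\tag{7}$$
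If $m\in\mathcal M$ and $p\mid c_m$, then $1\le v_p(N_m)<E$. Hence $v_p(N_m)$ is coprime to $m$.

*Irreducibility.* Suppose that $g$ is a factor of degree $k$ with $1\le k\le n/2$. For $m$ and $p$ as above, $v_p(g(0))=t_pv_p(N_m)/m$ is an integer. So $t_p\in\{0,m\}$, and
$$(t_p-\theta m)^2/m\ge\theta^2m\ge k^2/(2n).$$
Lemma 4.1 and (7) now give $k\ll\log E\le\log n$. But Proposition 3.1 gives $k\ge n^{1/4}$. Hence $f$ is irreducible.

*The group.* By (7), more than $n/E$ elements $m\in\mathcal M$ have $c_m>1$. For each of them, $G$ contains an $m$-cycle by Lemma 2.3(a).

Suppose that $G$ has blocks of size $b$ with $1<b<n$. A block containing both a moved point and a fixed point of such a cycle would contain its whole support. This is impossible, since $m>n/2$. So the support is a union of blocks, and $b\mid m$. In particular $b>E$. Yet $b$ divides more than $n/E$ positive integers up to $n$, a contradiction. Thus $G$ is primitive, and (G2) applies. ∎

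## 5. Traces and linear forms in logarithms

Let $\alpha_1,\dots,\alpha_w$ be positive integers, and put $\Omega=\prod_j(2+\log\alpha_j)$. Consider linear forms in the $\log\alpha_j$ with integer coefficients of absolute value at most $B$, where $B\ge3$. We use two lower bounds.

- **(L1)** (Matveev [M].) If the value $\Lambda$ of such a form is nonzero, then $\log|\Lambda|\ge-C_0^w\,\Omega\log B$, with $C_0$ absolute.
- **(L2)** (Gaudron [Ga, Théorème 2.1], extending Loxton [L].) If the values $\Lambda_1,\dots,\Lambda_\ell$ of such forms are linearly independent over $\mathbb Q$, then
$$\log\max_i|\Lambda_i|\ge-C(w)\,(\Omega\log\Omega)^{1/\ell}\log(B\Omega).$$

For (L2), apply Gaudron's theorem over $\mathbb Q$ with $\mathfrak e=e$. For forms with rational coefficients, his rank parameter equals the dimension of the $\mathbb Q$-span of the $\Lambda_i$.

**Proposition 5.1.** *If $f$ is reducible, then $\log N\ll_\varepsilon n^\varepsilon$ for every $\varepsilon>0$.*

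*Proof.* Let $g$ be a factor of degree $k$ with $0<k<n$, and put
$$T=\sum_{g(x)=0}(x+s)\in\mathbb Z.$$
Taking real parts and using Lemma 2.1(a), we get $|T|\le n^2$, however large $s$ is.

Let $j\in\{0,1,3\}$, and let $p$ be a prime dividing $s+j$. Then $f\equiv f_{n,-j}=X^{n-j}h_j\pmod p$, where
$$h_0=1,\qquad h_1=X-n,\qquad h_3=(X-n)^3-3n(X-n)-2n.$$
The sum of the roots of $g$ is $T-ks\equiv T+jk\pmod p$. So $T+jk$ is, in $\overline{\mathbb F}_p$, the sum of some of the roots of $h_j$. With $U=T+3k$, it follows that $p\mid D_j$, where
$$D_0=T,\qquad D_1=(T+k)(T+k-n),\qquad D_3=U(U-3n)\,h_3(U)\,h_3(3n-U).$$
Each $|D_j|$ is at most $n^{O(1)}$.

The polynomial $h_3$ has no integer root. Indeed, $y^3=n(3y+2)$ implies $3y+2\mid8$, and then $n\le2$. So the vanishing of $D_0$, $D_1$, $D_3$ means, respectively,
$$T=0,\qquad T\in\{-k,\ n-k\},\qquad T\in\{-3k,\ 3(n-k)\}.$$
These conditions are mutually exclusive, so at least two of the $D_j$ are nonzero. Hence there are $i<j$ in $\{0,1,3\}$ such that the set $\mathcal P$ of primes dividing $(s+i)(s+j)$ satisfies $\prod_{p\in\mathcal P}p\le n^{O(1)}$.

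Now $\Lambda=\log\frac{s+j}{s+i}$ lies in $(0,3/s]$. It is a linear form in the $\log p$, $p\in\mathcal P$, with coefficients $O(\log(s+3))$. We may assume $s\ge20$. By (L1),
$$\frac{\log s}{\log\log s}\ll\prod_{p\in\mathcal P}C_0(2+\log p)\ll_\varepsilon n^{\varepsilon/2}.$$
The last step holds because, for any $\eta>0$, all but finitely many primes satisfy $C_0(2+\log p)\le p^\eta$. The proposition follows. ∎

Propositions 3.2, 4.2 and 5.1 already prove irreducibility for all large $n$ and all $r$. The next argument follows Loxton's treatment of perfect powers in short intervals [L].

**Proposition 5.2.** *Fix $\delta>0$ and $C_1\ge1$. If $n$ is large in terms of these and $n^\delta\le\log N\le n^{C_1}$, then $G\supseteq A_n$.*

*Proof.* Implied constants may depend on $\delta$ and $C_1$. By Proposition 5.1, $G$ is transitive. Suppose that $G\not\supseteq A_n$. By (G1) and Lemma 2.3(a), for each prime $m\in(n/2,n-3]$ there is a positive integer $z_m$ with $c_m=z_m^m$.

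There are at least $n/(3\log n)$ such primes. By (6), at least $n/(6\log n)$ of them satisfy
$$\omega(b_m)\le24,\qquad\log a_m\le12(\log n)^2.$$
Call these primes *good*. For good $m$, the number $\log N_m$ is a linear form in $\log a_m$, $\log z_m$ and at most 24 logarithms of primes $p\le n$. Its coefficients are at most $n^{O(1)}$. Also, for $m\ne m'$,
$$0<|\log(N_m/N_{m'})|\le n/s\le N^{-1/2}.$$

If two good primes had $z_m=z_{m'}=1$, then (L1) would give $\log N\le(\log n)^{O(1)}$, which is false. So, with $\ell=\lceil2C_1\rceil$, we can choose distinct good primes $m_0,\dots,m_\ell$ with every $z_{m_i}>1$.

Each $N_{m_i}$ has a prime factor greater than $n$, and this prime divides no other $N_m$. Hence the numbers $\Lambda_i=\log(N_{m_i}/N_{m_0})$, $1\le i\le\ell$, are linearly independent over $\mathbb Q$.

Put $h=2(\log N)/n$. Then $\log n\le\log z_{m_i}\le h\le n^{C_1}$. The forms $\Lambda_i$ involve at most $26(\ell+1)$ logarithms, and $\Omega\le(\log n)^{O(1)}h^{\ell+1}$. By (L2),
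$$\tfrac14nh=\tfrac12\log N\le(\log n)^{O(1)}h^{1+1/\ell}.$$
Thus $n\le(\log n)^{O(1)}n^{1/2}$, which is false for large $n$. ∎

## 6. Runge's method for very large $s$

**Proposition 6.1.** *For each $t\ge1$ there is an effective constant $C_t'$ with the following property. If $n\ge\max(5,t+2)$ and $\log s\ge n^{C_t'}$, then $G$ is $t$-transitive.*

The polynomial bound for $\log s$ is essential, because it must meet the range of Proposition 5.2. To obtain it we use a Wronskian, as in the Siegel–Shidlovskii method.

In this section implied constants depend only on $t$. Call a number *moderate* if its modulus is at most $\exp(n^{O(1)})$. Call a polynomial over $\mathbb Z$ in $O(1)$ variables *moderate* if it has degree $n^{O(1)}$ and moderate coefficients. Sums, products and determinants formed from $n^{O(1)}$ uniformly moderate objects are moderate.

*Proof.* **Step 1: the generic group.** Let $\sigma$ be a variable, and put
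$$F(y,\sigma)=f_{n,\sigma}(y-\sigma)\in\mathbb Z[y,\sigma].$$
At $\sigma=m-n$, the Newton polygon of $f_{n,\sigma}$ gives $m$ roots of valuation $1/m$, as in Lemma 2.3(a). The other roots specialize to nonzero roots, which are simple by (1). So the local monodromy is an $m$-cycle.

An $n$-cycle, an $(n-1)$-cycle and a transposition generate $S_n$. Hence $F$ has Galois group $S_n$ over $\mathbb C(\sigma)$, and so also over $\mathbb Q(\sigma)$.

Let $\Delta(\sigma)\ne0$ be the resultant of $F$ and $F_y$ with respect to $y$. It is moderate, and $\Delta=U_0F+U_1F_y$ with moderate $U_0,U_1\in\mathbb Z[y,\sigma]$.

**Step 2: the branches at infinity.** Put $\sigma=\tau^{-2}$. From $\sum_nf_{n,\sigma}(X)z^n/n!=e^{Xz}(1-z)^{-\sigma}$ we get
$$\Phi(Y,\tau):=\tau^nF(Y/\tau,\tau^{-2})=n!\,[z^n]\exp\Big(Yz+\sum_{l\ge2}\frac{\tau^{l-2}z^l}l\Big).$$
So $\Phi$ is a moderate polynomial, monic in $Y$, with $\Phi(-Y,-\tau)=(-1)^n\Phi(Y,\tau)$. Moreover
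$$H(Y):=\Phi(Y,0)=(-i)^n\mathrm{He}_n(iY),$$
where $\mathrm{He}_n$ is the Hermite polynomial. The roots $\eta_1,\dots,\eta_n$ of $H$ are therefore distinct and lie on the imaginary axis.

Let $Y_i(\tau)\in\mathbb Q(\eta_i)[[\tau]]$ be the root of $\Phi$ with $Y_i(0)=\eta_i$, and put $y_i=Y_i/\tau$. We need two estimates for these series.

- The discriminant of $\Phi$ in $Y$ is a moderate polynomial in $\tau$ with nonzero constant term. So there is $0<\rho<1$, with $1/\rho$ moderate, such that the $Y_i$ are holomorphic with moderate values on $|\tau|\le\rho$.
- Put $D=|\operatorname{disc}H|$. Then $Y_i(D^2\tau)$ has algebraic integer coefficients. Indeed, $D/H'(\eta_i)$ is an algebraic integer. Dividing $\Phi(\eta_i+Dw,D^2\tau)=0$ by $DH'(\eta_i)$ expresses $w$ as a polynomial in the ideal $(w^2,\tau)$ with algebraic integer coefficients. This equation determines $w$ recursively.

Thus the first $n^{O(1)}$ coefficients of the $Y_i$ are moderate and have a moderate common denominator.

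Define $\iota\in S_n$ by $\eta_{\iota(i)}=-\eta_i=\overline{\eta_i}$. Then $\iota\ne1$. By uniqueness of the branches,
$$y_{\iota(i)}(\tau)=y_i(-\tau),\qquad y_{\iota(i)}(\tau)=\overline{y_i(\tau)}\quad(\tau\text{ real}).\tag{8}$$
We may assume $\tau_0:=s^{-1/2}<\rho$, and we label the roots of $f$ as $y_i(\tau_0)-s$. By (8), complex conjugation acts on them as $\iota$. Hence $\iota\in G$.

**Step 3: a proper subspace.** Let $\mathcal X$ be the set of $t$-tuples of distinct indices. Suppose that $G$ has an orbit $\mathcal O\ne\mathcal X$ on $\mathcal X$. Let $V\subseteq\mathbb Q^{\mathcal X}$ be the span of the indicator functions $1_{\gamma\mathcal O}$, $\gamma\in S_n$, and put $d=\dim V\le n^t$.

Let $V^+$ be the subspace of $V$ fixed by $\iota$. Then $1_{\mathcal O}\in V^+$. Also $V^+\ne V$. For otherwise the kernel of the action of $S_n$ on $V$ would be a nontrivial normal subgroup. It would then contain $A_n$, which is transitive on $\mathcal X$, and this would force $\mathcal O=\mathcal X$.

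For $v\in V$ and a polynomial $P(\sigma,u_1,\dots,u_t)$, put
$$\langle v,P\rangle=\sum_{\mathbf i\in\mathcal X}v(\mathbf i)\,P(\sigma,y_{i_1},\dots,y_{i_t})\in\mathbb C((\tau)).$$
If $v\in V^+$, this series is even in $\tau$ by (8). It is then a Laurent series in $1/\sigma$.

**Step 4: an auxiliary function.** Put $K=1+d\deg\Delta$ and $B=d(tn+K)$. Let $\mathcal W$ be the space of rational polynomials $P$ of degree less than $B$ in $\sigma$ and less than $n$ in each $u_a$. Define
$$\mathcal W_0=\{P\in\mathcal W:\langle v,P\rangle=O(\sigma^{-K})\text{ for all }v\in V^+\},$$
$$\mathcal W_1=\{P\in\mathcal W:\langle v,P\rangle=0\text{ for all }v\in V\}.$$

By Vandermonde's determinant, the monomials $u^{\mathbf e}$ with $0\le e_a<n$, evaluated at the tuples $(y_{i_1},\dots,y_{i_t})$, span all functions $\mathcal X\to\mathbb C((\tau))$. So $d$ of them give functionals on $V$ that are independent over $\mathbb C((\tau))$. Multiplying these by $1,\sigma,\dots,\sigma^{B-1}$ shows that
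$$\operatorname{codim}\mathcal W_1\ge dB.$$

For $v\in V^+$, the series $\langle v,P\rangle$ has degree less than $B+tn$ in $\sigma$. So the linear system defining $\mathcal W_0$ has rank over $\overline{\mathbb Q}$ at most
$$(d-1)(B+tn+K)<dB.$$

We show that this system is equivalent over $\overline{\mathbb Q}$ to one with moderate integer coefficients. Let $\Pi$ be the orthogonal projection of $\mathbb Q^{\mathcal X}$ onto $V^+$. Its entries have a moderate common denominator, since $V^+$ has a basis of vectors $1_{\gamma\mathcal O}+1_{\iota\gamma\mathcal O}$. Let $p_j(\mathbf i)$ be the coefficient of $\tau^j$ in $P(\sigma,y_{i_1},\dots,y_{i_t})$. The system says that $\Pi p_j=0$ for $-2B-tn<j<2K$. By Vandermonde again, it is equivalent to
$$\sum_{\mathbf i\in\mathcal X}\eta_{i_1}^{e_1}\cdots\eta_{i_t}^{e_t}\,(\Pi p_j)(\mathbf i)=0\qquad(0\le e_a<n,\ \ -2B-tn<j<2K).\tag{9}$$

An automorphism of $\overline{\mathbb Q}$ permutes the $\eta_i$ and the series $Y_i$ by the same permutation, and this permutation commutes with $\iota$. It therefore preserves $V^+$ and commutes with $\Pi$. Hence the equations (9), which are linear in the coefficients of $P$, have rational coefficients. By Step 2, clearing denominators turns these into moderate integers.

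There are $n^{O(1)}$ equations and unknowns. So $\operatorname{codim}\mathcal W_0<dB$, and by Cramer's rule $\mathcal W_0$ has a basis of moderate polynomials. Some member $P$ of this basis lies outside $\mathcal W_1$. Put
$$\Theta=\langle1_{\mathcal O},P\rangle.$$
Its conjugates over $\mathbb C(\sigma)$ are the functions $\langle1_{\gamma\mathcal O},P\rangle$, and these are not all zero. Thus $\Theta\ne0$ and $\Theta=O(\sigma^{-K})$.

**Step 5: vanishing at $s$.** Let $\partial=\Delta(\sigma)\,d/d\sigma$. Then $\partial y_i=-(U_1F_\sigma)(y_i,\sigma)$. Hence $\partial^j\Theta=\langle1_{\mathcal O},P_j\rangle$, where $P_j$ is obtained from $P$ by $j$ applications of the operator
$$\Delta\frac{\partial}{\partial\sigma}-\sum_{a=1}^t(U_1F_\sigma)(u_a,\sigma)\frac{\partial}{\partial u_a}.$$

Let $0\le j<d$. Each application adds $n^{O(1)}$ to the degree and to the logarithmic height, so $P_j$ is moderate. By the choice of $K$, we have $\partial^j\Theta=O(\sigma^{-1})$. So $\partial^j\Theta$ is holomorphic on $|\tau|\le\rho$, vanishes at $\tau=0$, and is moderate on $|\tau|=\rho$. If $C_t'$ is large enough, Schwarz's lemma gives
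$$|\partial^j\Theta(\tau_0)|\le\exp(n^{O(1)})\,s^{-1/2}<1.$$
But $\partial^j\Theta(\tau_0)$ is an algebraic integer fixed by $G$, so it lies in $\mathbb Z$. Therefore
$$\partial^j\Theta(\tau_0)=0\qquad(0\le j<d).\tag{10}$$

**Step 6: the Wronskian.** Choose conjugates $\Theta_1=\Theta,\Theta_2,\dots,\Theta_q$ that form a basis of the $\mathbb C$-span of all the conjugates of $\Theta$. Then $q\le d$, and
$$W=\det(\partial^j\Theta_a)_{0\le j<q,\ 1\le a\le q}$$
is a nonzero element of $\mathbb Z[\sigma,y_1,\dots,y_n]$.

The group $S_n$ commutes with $\partial$ and acts linearly on this span. So it multiplies $W$ by a character, and it fixes $W^2$. Thus $W^2$ lies in $\mathbb Q(\sigma)$ and is integral over $\mathbb Z[\sigma]$. Hence $W^2\in\mathbb Z[\sigma]$.

On $|\sigma|=1$ all roots of $F$ are moderate, and so are the values of $W^2$. By Cauchy's formula, the coefficients of $W^2$ are moderate. By (10), $W^2$ vanishes at $\sigma=s$. So $s$ divides its lowest nonzero coefficient, and $\log s\le n^{O(1)}$. This is a contradiction if $C_t'$ is large enough. ∎

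## 7. Proof of the Theorem

Take $A$ and $\delta$ from Proposition 4.2, and put $C_1=C_6'+1$. There is an effective $n_0$ such that, for $n\ge n_0$, we have $G\supseteq A_n$ in each of the following ranges.

| Range | Reason |
|---|---|
| $N\le n^A$ | Proposition 3.2 |
| $n^A\le N\le\exp(n^\delta)$ | Proposition 4.2 |
| $\exp(n^\delta)\le N\le\exp(n^{C_1})$ | Proposition 5.2 |
| $N\ge\exp(n^{C_1})$ | Proposition 6.1 with $t=6$, and (G3) |

These ranges cover every $r\ge0$.

For each $n$ with $5\le n<n_0$, apply Proposition 6.1 with $t=n-2$. Once $r$ exceeds an effective bound, $G$ is $(n-2)$-transitive. It then has order at least $n!/2$, so it contains $A_n$. In all these cases $G$ is transitive, so $f$ is irreducible.

Finally, the case $n\le4$ is [H, Theorem 6.3(a)]. ∎

## References

- [C] R. F. Coleman, *On the Galois groups of the exponential Taylor polynomials*, Enseign. Math. 33 (1987), 183–189.
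- [D] Deng, *A proof of the irreducibility conjecture for Legendre polynomials*, arXiv:2609.22336.
- [DM] J. D. Dixon and B. Mortimer, *Permutation Groups*, Springer, 1996.
- [F] M. Filaseta, *The irreducibility of all but finitely many Bessel polynomials*, Acta Math. 174 (1995), 383–397.
- [FR] C. Favre and J. Rivera-Letelier, *Équidistribution quantitative des points de petite hauteur sur la droite projective*, Math. Ann. 335 (2006), 311–361.
- [FT] M. Filaseta and O. Trifonov, *The irreducibility of the Bessel polynomials*, J. reine angew. Math. 550 (2002), 125–140.
- [Ga] É. Gaudron, *Minorations simultanées de formes linéaires de logarithmes de nombres algébriques*, Bull. Soc. Math. France 142 (2014), 1–62. Numbering as in arXiv:1004.3652.
- [Gr] E. Grosswald, *Bessel Polynomials*, Lecture Notes in Math. 698, Springer, 1978.
- [H] F. Hajir, *Algebraic properties of a family of generalized Laguerre polynomials*, Canad. J. Math. 61 (2009), 583–603. Numbering as in arXiv:math/0406307.
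- [HR] H. Halberstam and H.-E. Richert, *Sieve Methods*, Academic Press, 1974.
- [HW] F. Hajir and S. Wong, *Specializations of one-parameter families of polynomials*, Ann. Inst. Fourier 56 (2006), 1127–1163.
- [J] G. A. Jones, *Primitive permutation groups containing a cycle*, Bull. Aust. Math. Soc. 89 (2014), 159–165.
- [JLS] A. Jindal, S. Laishram and R. Sarma, *Irreducibility and Galois groups of generalized Laguerre polynomials $L_n^{(-1-n-r)}(x)$*, J. Number Theory 183 (2018), 388–406.
- [L] J. H. Loxton, *Some problems involving powers of integers*, Acta Arith. 46 (1986), 113–123.
- [M] E. M. Matveev, *An explicit lower bound for a homogeneous rational linear form in the logarithms of algebraic numbers II*, Izv. Math. 64 (2000), 1217–1269.
- [ND] K.-H. Nguyen-Dang, *Arithmetic of Jacobi polynomials*, arXiv:2611.35364.
- [NS] S. G. Nair and T. N. Shorey, *Extension of irreducibility results on generalised Laguerre polynomials $L_n^{(-1-n-s)}(x)$*, arXiv:2203.00248.
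- [Sz] G. Szegő, *Orthogonal Polynomials*, 4th ed., Amer. Math. Soc., 1975.
- [T] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford, 1986.
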